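\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\na}{\nabla}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title[Accumulating energy levels of minimising tangent maps]{Accumulating energy levels of minimising tangent maps into analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

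\begin{document}

\begin{abstract}
We study the energies of the harmonic spheres which model singularities of energy minimising maps into a closed analytic manifold. For three dimensional domains these energies form a discrete set, and a conjecture of Simon and Lin predicts the same for all harmonic $2$-spheres. We show that in high dimensions discreteness fails even for minimisers. We construct an analytic metric on $\CP^{11}\times S^{23}$ and minimising tangent maps on $\R^{24}$ with isolated singularities, whose links lie in infinitely many homotopy classes and whose densities accumulate. In particular, the \L ojasiewicz--Simon inequality does not extend to the singular links of minimising tangent maps.
\end{abstract}

\maketitle

\section{Introduction}

Let $(N,g)$ be a closed Riemannian manifold and let
$$E(\Phi)=\tfrac12\int\abs{\na\Phi}_g^2$$
be the Dirichlet energy. A map $\Phi\in H^1_{loc}(\R^n,N)$ is called minimising if no compactly supported modification lowers its energy, and a \emph{minimising tangent map} if it is also homogeneous of degree zero. By the work of Schoen and Uhlenbeck \cite{SU} and Luckhaus \cite{Lu}, these are precisely the maps that arise by blowing up a minimiser at an interior point. Such a map is determined by its link $\om=\Phi\vert_{S^{n-1}}$, which is a possibly singular harmonic sphere, and its density at the origin is $E(\om)/(n-2)$. Up to this factor, the densities of all $n$ dimensional minimisers are thus recorded in the spectrum
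$$\Xi_n(N,g):=\{E(\om):\ \om\text{ is the link of a minimising tangent map }\R^n\to N\}.$$

Simon and Lin conjectured that for analytic targets the energies of all harmonic maps $S^2\to N$ form a discrete set, see \cite{Lin,R}. The difficulty is that harmonic spheres can degenerate, and so leave every neighbourhood on which Simon's \L ojasiewicz inequality \cite{S1} is available. Rupflin \cite{R} obtained \L ojasiewicz estimates near several types of bubble trees. She deduced that twice the lowest energy is not an accumulation point for analytic $3$-manifolds whose spheres of lowest energy are unbranched, non-degenerate and transversal. The recent notes \cite{Y} exclude accumulation along any degeneration into two spheres.

For the spheres that occur in $\Xi_3$ discreteness is classical. Links of bounded energy are smoothly compact, so \cite{S1} applies, and this fact is an ingredient of Simon's proof \cite{S2} that singular sets of minimisers are rectifiable. The same reasoning shows that only finitely many energies and homotopy classes occur below any energy bound, as long as all links in the dimension under consideration are smooth. For uses of such finiteness see \cite{Li}, and \cite{Ed} in the case of minimal hypersurfaces. For some special targets the minimising tangent maps with smooth links have even been classified in low dimensions \cite{BCL,GGZ}.

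It is natural to ask whether discreteness survives when links can be singular. Without the minimising property it does not. For $3\le m\le6$, Bizo\'n and Chmaj \cite{BC} found smooth harmonic maps $S^m\to S^m$ whose energies accumulate at the energy of the singular equator map. As Corlette and Wald \cite{CW} explained, these maps exist because the equator map has infinite Morse index. Such an oscillation cannot take place at the singularities of a minimiser, and we know of no previous example of an analytic target for which some $\Xi_n$ has an accumulation point. Our main result provides one.

\begin{thm}\label{thm:main}
There exist an analytic metric $g$ on $N=\CP^{11}\times S^{23}$, constants $c,C>0$ and, for every sufficiently large integer $k$, a smooth harmonic map $\om_k:S^{23}\to(N,g)$ with the following properties.
\begin{enumerate}
\item[(i)] The map $x\mapsto\om_k(x/\abs x)$ is a minimising tangent map. On each ball it is the only minimiser with its boundary values.
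\item[(ii)] The second component of $\om_k$ is a map $S^{23}\to S^{23}$ of degree $k$.
\item[(iii)] The maps $\om_k$ converge strongly in $H^1$ to the link $\om_\infty$ of the minimising tangent map
$$\Phi_\infty(z,y)=\big([z:0],(z/\abs z,0)\big),\qquad(z,y)\in\C^{11}\times\C=\R^{24},$$
and
$$e^{-Ck^2}\le E(\om_\infty)-E(\om_k)\le e^{-ck^2}.$$
\end{enumerate}
\end{thm}

So for a fixed analytic target, a bound on the density does not restrict minimising tangent maps to finitely many densities or to finitely many homotopy classes, even if their singularities are isolated. The failure occurs at a tangent map of the simplest non-isolated type, a cylinder over a cone with smooth link. Two consequences are the following.

\begin{cor}\label{cor:spectrum}
For every $n\ge24$ and every $j\ge1$ there is a closed, simply connected analytic manifold whose spectrum $\Xi_n$ has non-empty $j$-th derived set. In particular this spectrum is not discrete.
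\end{cor}

\begin{cor}\label{cor:Loj}
Let $N$, $g$ and $\om_\infty$ be as in Theorem \ref{thm:main}, and let $\Psi$ be any function with $\Psi(0)=0$. There is no $H^1$ neighbourhood of $\om_\infty$ in which all smooth maps $\om$ satisfy
$$\abs{E(\om)-E(\om_\infty)}\le\Psi(\norm{\tau(\om)}),$$
whichever norm is used to measure the tension field $\tau(\om)$.
\end{cor}

\begin{rmk}
These results do not decide the conjecture of Simon and Lin for $2$-spheres, or the discreteness of $\Xi_n$ for $4\le n\le23$. We have not tried to optimise the dimension. Our energies accumulate from below, so they also leave open the one-sided inequality, for $E(\om)\ge E(\om_\infty)$, which is relevant to the uniqueness of tangent maps at a point.
\end{rmk}

\textbf{Outline of the paper:}\\
The maps $[z:e^{-L}y]$ into $\CP^{11}$ are holomorphic. Their links all have the same energy, and they smooth out the singular circle of $[z:0]$ inside a tube of width $e^{-L}$. We choose the metric so that, inside this tube, the map into $S^{23}$ is forced to acquire a component with a free phase, and we let this phase wind $k$ times along the tube. The winding costs an energy of order $k^2e^{-22L}$, while a further term in the metric yields a gain of order $Le^{-22L}$. This produces harmonic maps with $L\ge ck^2$.

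The main point is that the resulting cones minimise, although nothing topological prevents a competitor from unwinding the phase. Removing one turn gains an amount of order $ke^{-22L}$. It however requires a vortex, whose cost is of order $Le^{-22L}$ and hence much larger.

Several ingredients are adapted from other settings. A loop stabilised by a trapped winding phase is familiar from the theory of superconducting strings \cite{Wi,DS}. Our ansatz is a join in the sense of Smith \cite{Sm}, and we design the metric by completing squares in the manner of Bogomolny. Smoothings of the singular link of a cylinder play a central role in Sz\'ekelyhidi's work \cite{Sz}. The use of Hardy's inequality to prove minimality goes back to J\"ager and Kaul \cite{JK}. From Ginzburg--Landau theory we take the division by a given solution \cite{LM} and a Jacobian estimate of the type proved by Jerrard and Soner \cite{JS}; see \cite{AR} for a related competition between winding and vortices on an annulus.

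We construct the metric in Section \ref{sect:construction} and state the key lemmas in Section \ref{sect:key}. The main results are derived from them in Section \ref{sect:main}, and the lemmas are proved in Sections \ref{sect:energy} and \ref{sect:forms}.

\section{Construction of the target and of the equivariant maps}\label{sect:construction}

We write points of $N$ as $([Z:Z_0],(\psi_1,\psi_2))$ with $Z,\psi_1\in\C^{11}$ and $Z_0,\psi_2\in\C$, and consider the analytic functions
$$p=\frac{\abs Z^2}{\abs Z^2+\abs{Z_0}^2},\qquad b=\abs{\psi_1}^2$$
from $N$ to $[0,1]$. We normalise the Fubini--Study metric $g_{FS}$ so that the projection from the unit sphere is a Riemannian submersion. Denoting the complex structure by $J$, we define analytic quadratic forms on $\CP^{11}$ by
$$h_1=\frac{\abs Z^2\abs{dZ}^2-\abs{\langle dZ,Z\rangle_\C}^2}{20(\abs Z^2+\abs{Z_0}^2)^2},\qquad h_2=\tfrac14(dp\circ J)^2.$$
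The coefficients of our metric are built from
$$a(p)=1+20p,\qquad b_*(p)=\frac{240p}{240p+(1-p)^{21}},\qquad G(p)=p^2(1-p)^{11}.$$
The denominator of $b_*$ is at least $1$ on $[0,1]$. Hence $b_*$ is analytic there and
\begin{equation}\label{est:bstar}
0\le1-b_*\le(1-p)^{21}.
\end{equation}
We set $U(p,b):=40B+T+R$, where
\begin{equation}\label{def:BTR}
\begin{aligned}
B&=\tfrac12ab-10\textstyle\int_0^pb_*,\\
T&=a^2b(1-b)+40p(1-p)(b-b_*),\\
R&=(a^2+p^2)(b-b_*)^2.
\end{aligned}
\end{equation}
Expanding gives $U=U_0(p)+U_1(p)b+p^2(b-b_*)^2$ for
\begin{align*}
U_0&=a^2b_*^2-40p(1-p)b_*-400\textstyle\int_0^pb_*,\\
U_1&=a^2(1-2b_*)+40p(1-p)+20a.
\end{align*}
Here $U_0=O(p^2)$, $U_1(0)=21$ and $U_1'(0)=40-480+40+400=0$, while $U_1(1)=-21$. Thus there is a function $W$, analytic near $[0,1]^2$, so that
\begin{equation}\label{eq:U}
U=21b+p^2W,\qquad U_{bb}=2p^2,\qquad U_b(1,1)=-21.
\end{equation}
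We now define
\begin{equation}\label{def:g}
g=g_{FS}+\de(g_{S^{23}}+h),\qquad h=\big(W(p,b)+(1-p)^{11}\big)h_1-(1-p)^9h_2.
\end{equation}
For small $\de>0$ we have $\de\abs h\le\frac12g_{FS}$, so $g$ is an analytic Riemannian metric.

\begin{rmk}
In what follows $c$ and $C$ denote positive constants which depend on neither $\de$ nor $k$. All claims are made for $\de$ below a small absolute constant and for $k\ge k_0(\de)$. Limits $k\to\infty$ are taken with $\de$ fixed.
\end{rmk}

On the domain $\C^{11}\times\C$ we use the coordinates
$$z=r\hat z,\quad\hat z\in S^{21},\qquad y=e^{t+i\varphi},\qquad s=\log(r/\abs y).$$
To functions $\beta,\ga:\R\to[0,\frac\pi2]$ we associate the homogeneous map $\Phi=(u,\psi)$ given by
\begin{equation}\label{def:ansatz}
u=[\sin\beta(s)\,\hat z:\cos\beta(s)\,e^{i\varphi}],\qquad\psi=(\sin\ga(s)\,\hat z,\ \cos\ga(s)\,e^{ik\varphi}).
\end{equation}
Along this map $p=\sin^2\beta$ and $b=\sin^2\ga$. Each of the $20$ unit directions of $S^{21}$ orthogonal to the Hopf fibre is mapped by $u$ to a vector of length $\sqrt p$ which is complex orthogonal to $\na p$. The Hopf direction and $\partial_\varphi$ are mapped to multiples of $J\na p$ of length $\sqrt{p(1-p)}$. As $\abs{\na p}_{FS}^2=4p(1-p)$ and $\abs{\na s}^2=r^{-2}+\abs y^{-2}$, we obtain
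\begin{equation}\label{eq:densities}
\begin{aligned}
\abs{\na u}^2&=(\beta'^2+p(1-p))(r^{-2}+\abs y^{-2})+20p\,r^{-2},\\
\abs{\na\psi}^2&=\ga'^2(r^{-2}+\abs y^{-2})+21b\,r^{-2}+k^2(1-b)\abs y^{-2},\\
\tr u^*h_1&=p^2r^{-2},\qquad\tr u^*h_2=p^2(1-p)^2(r^{-2}+\abs y^{-2}).
\end{aligned}
\end{equation}
Here and below the norms of $\na u$ and $\na\psi$ refer to the standard metrics. In particular $\tr\Phi^*h=p^2Wr^{-2}-G\abs y^{-2}$.

On the unit sphere we have $r^2=\si(s):=e^{2s}/(1+e^{2s})$, and the volume element is $\mu r^2\abs y^2\,ds\,d\varphi\,d\hat z$ for
$$\mu:=\si^{10},\qquad\text{which satisfies}\qquad\mu'=20(1-\si)\mu.$$
The link of $\Phi$ therefore has energy $\pi\abs{S^{21}}\,\EE_k(\beta,\ga)$, where
\begin{equation}\label{def:Ek}
\begin{aligned}
\EE_k(\beta,\ga)&=\int_\R\mu\big[\beta'^2+p(1-p)+20(1-\si)p\big]ds\\
&\quad+\de\int_\R\mu\big[\ga'^2+(1-\si)U+\si(k^2(1-b)-G)\big]ds.
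\end{aligned}
\end{equation}
The map $\Phi_\infty$ corresponds to $\beta=\ga=\frac\pi2$, for which \eqref{def:Ek} equals $\EE_\infty:=1+2\de B(1,1)$.

Our model profiles $\beta_*,\ga_*:\R\to(0,\frac\pi2)$ are defined by $\tan\beta_*=e^s$ and $\sin^2\ga_*=b_*(\sin^2\beta_*)$. Along them $\tan^2\ga_*=240p(1-p)^{-21}$, so they solve
\begin{equation}\label{eq:model}
\beta'=\sin\beta\cos\beta,\qquad\ga'=a(p)\sin\ga\cos\ga,\qquad b=b_*(p).
\end{equation}

\section{Key lemmas}\label{sect:key}

Let $\mathcal A_k$ be the set of pairs $(\beta,\ga)\in H^1_{loc}(\R,[0,\frac\pi2]^2)$ with $\EE_k(\beta,\ga)<\infty$ and $\beta\ge\frac\pi4$ on $[-k,\infty)$. Our first lemma provides the profiles of the maps $\om_k$.

\begin{lemma}\label{lemma:existence}
The functional $\EE_k$ has a minimiser $(\beta,\ga)$ in $\mathcal A_k$, and
\begin{equation}\label{est:gap}
e^{-Ck^2}\le\EE_\infty-\EE_k(\beta,\ga)\le e^{-ck^2}.
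\end{equation}
There is a number $L=L_k\ge ck^2$ so that $p\ge\frac12$ for $s\ge-L$, and so that, as $k\to\infty$,
\begin{equation}\label{eq:convergence}
(\beta,\ga)(\cdot-L)\to(\beta_*,\ga_*)\quad\text{uniformly on every half-line }[s_*,\infty).
\end{equation}
\end{lemma}

From now on $\Phi_k=(u,\psi)$ denotes the map \eqref{def:ansatz} defined by this minimiser. We write $\rho=\cos\ga=\abs{\psi_2}$ and introduce the potentials
$$V_2=\abs{\na\psi}^2+r^{-2}(U_b-21)b,\qquad V_1=V_2-r^{-2}(U_b-21).$$

\begin{lemma}\label{lemma:profile}
The map $\Phi_k:\R^{24}\to(N,g)$ is weakly harmonic and is smooth away from the origin. The function $\ga$ increases strictly from $0$ to $\frac\pi2$, and there is an absolute constant $A\ge1$ so that
\begin{gather}
\abs{\na u}^2\le22\,r^{-2},\label{est:gradu}\\
\rho\ge c\ \text{ for }s\le A-L,\qquad(\log\rho)'\le-15\ \text{ for }s\ge A-L,\label{est:rho}\\
V_2\le0\ \text{ for }s\ge-\tfrac23L.\label{est:V2}
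\end{gather}
\end{lemma}

By \eqref{eq:U} and \eqref{eq:densities}, the harmonic map equation for the second component reads
\begin{equation}\label{eq:psi}
-\Delta\psi_i=V_i\psi_i,\qquad i=1,2.
\end{equation}
For each $k$ the functions $r^2V_i$ are bounded. Hardy's inequality in the variable $z\in\R^{22}$,
\begin{equation}\label{est:Hardy}
\int\abs{\na w}^2\ge100\int r^{-2}\abs w^2,
\end{equation}
hence shows that the quadratic forms
$$Q_i(w)=\int_{\R^{24}}\abs{\na w}^2-V_i\abs w^2$$
are continuous on $H^1(\R^{24})$. The next lemma is the core of the proof of minimality. Its second estimate is nonlinear, and it applies to perturbations which need not be small.

\begin{lemma}\label{lemma:forms}
Let $w_1\in H^1(\R^{24},\C^{11})$ and $w_2\in H^1(\R^{24},\C)$ have compact support, suppose that $\abs{w_2}\le2$, and set $m=\abs{\psi_2+w_2}^2-\rho^2$. Then
\begin{align}
Q_1(w_1)&\ge79\int r^{-2}\abs{w_1}^2,\label{est:Q1}\\
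Q_2(w_2)+\int r^{-2}p^2m^2&\ge c\int r^{-2}\big(m^2+e^{-2L}\abs{w_2}^2\big).\label{est:Q2}
\end{align}
\end{lemma}

The cost of unwinding enters the proof of \eqref{est:Q2} through the following estimate.

\begin{lemma}\label{lemma:vortex}
Equip $\R\times S^1$ with the measure $e^{22t}dt\,d\varphi$. If $M\ge2$ and if $\chi:\R\times S^1\to\C$ is Lipschitz and equals $1$ outside a compact set, then
$$\Big\vert\int\im(\bar\chi\,\partial_\varphi\chi)\Big\vert\le\frac C{\log M}\int\abs{\na\chi}^2+M^2(1-\abs\chi)^2.$$
\end{lemma}

\section{Proof of the main results}\label{sect:main}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\om_k$ be the link of $\Phi_k$, which is smooth and harmonic by Lemma \ref{lemma:profile}. Since $\ga$ increases from $0$ to $\frac\pi2$, its second component is a join of the identity of $S^{21}$ with a map of $S^1$ of degree $k$. This proves (ii).

To prove (i) we identify $\CP^{11}$ isometrically with the set of rank one projections in the space of Hermitian matrices with inner product $\frac12\tr(XY)$. The tangent space at $u$ consists of the matrices which are off-diagonal with respect to $u$ and $1-u$. We write $X^\top$ and $X^\perp$ for the tangential and normal parts of $X$.

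Let $(v,\phi)\in H^1_{loc}(\R^{24},N)$ agree with $\Phi_k=(u,\psi)$ outside a compact set, and put
$$F=v-u,\qquad w=\phi-\psi,\qquad\tilde b=\abs{\phi_1}^2,\qquad m=b-\tilde b=\abs{\phi_2}^2-\rho^2.$$
The identities $u^2=u$ and $v^2=v$ give
$$F^\perp=(1-2u)F^2,\qquad(\Delta u)^\perp=2(1-2u)\textstyle\sum_j(\partial_ju)^2.$$
The matrices $F$ and $\partial_ju$ are traceless and of rank at most two. Hence $\abs{F^\perp}=\abs F^2$ and $\abs{(\Delta u)^\perp}\le2\abs{\na u}^2$, so almost everywhere
\begin{equation}\label{est:normal}
\langle\na u,\na F^\perp\rangle=-\langle\Delta u,F^\perp\rangle\ge-2\abs{\na u}^2\abs F^2.
\end{equation}
We also have $\abs{\na F^\perp}\le C(\abs F\abs{\na F}+\abs{\na u}\abs F^2)$.

We extend $h$ smoothly to a family of quadratic forms on the space of Hermitian matrices, and write its contribution to the energy density of $(v,\phi)$ as $H(v,\na v,\tilde b)$. The function $H$ is smooth and is quadratic in its second argument. Let $\ell(F)$ be its derivative at $(u,\na u,b)$ in the direction $(F,\na F,0)$. As $F$ is bounded, Taylor's formula yields
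\begin{equation}\label{est:Taylor}
\begin{aligned}
\abs{H(v,\na v,\tilde b)-H(u,\na u,\tilde b)-\ell(F)}&\le C(\abs{\na F}^2+\abs{\na u}^2\abs F^2)\\
&\quad+C\abs m\abs{\na u}(\abs{\na F}+\abs{\na u}\abs F).
\end{aligned}
\end{equation}
Moreover $\abs{\ell(F^\perp)}\le C(\abs{\na F}^2+\abs{\na u}^2\abs F^2)$. Testing the harmonic map equation with the bounded $H^1$ field $(F^\top,0)$ shows that
$$\int2\langle\na u,\na F^\top\rangle+\de\,\ell(F^\top)=0.$$
We combine these facts with \eqref{est:normal}, \eqref{est:gradu} and \eqref{est:Hardy}. For
$$\mathcal D:=\int\abs{\na(v,\phi)}_g^2-\abs{\na\Phi_k}_g^2$$
this gives, with all norms taken in $L^2(\R^{24})$,
\begin{equation}\label{est:D}
\mathcal D\ge\big(1-\tfrac{88}{100}-C\de\big)\norm{\na F}^2-C\de\norm{\na F}\,\norm{m/r}+\de\,\mathcal G,
\end{equation}
where
$$\mathcal G=\int\abs{\na\phi}^2-\abs{\na\psi}^2+H(u,\na u,\tilde b)-H(u,\na u,b).$$

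We can compute $\mathcal G$ exactly. By \eqref{eq:U} and \eqref{eq:densities},
$$H(u,\na u,\tilde b)-H(u,\na u,b)=r^{-2}\big(-(U_b-21)m+p^2m^2\big).$$
Equation \eqref{eq:psi} and the identity $2\langle\psi_i,w_i\rangle=\abs{\phi_i}^2-\abs{\psi_i}^2-\abs{w_i}^2$ give
$$\int\abs{\na\phi}^2-\abs{\na\psi}^2=Q_1(w_1)+Q_2(w_2)+\int(V_2-V_1)m.$$
The terms which are linear in $m$ cancel, so Lemma \ref{lemma:forms} implies that
$$\mathcal G=Q_1(w_1)+Q_2(w_2)+\int r^{-2}p^2m^2\ge c\norm{m/r}^2+ce^{-2L}\norm{w/r}^2.$$
None of the constants depends on $\de$. We can thus fix $\de$ so small that \eqref{est:D} and Young's inequality yield
$$\mathcal D\ge\tfrac1{20}\norm{\na F}^2+c\de e^{-2L}\norm{w/r}^2$$
for all large $k$. This proves (i).

The energy bounds in (iii) follow from \eqref{est:gap}. By \eqref{eq:convergence} the maps $\om_k$ converge to $\om_\infty$ almost everywhere. Their energies converge as well, so after embedding $(N,g)$ isometrically in a Euclidean space we obtain strong convergence in $H^1$. Finally, $H^1_{loc}$ limits of minimising maps are minimising \cite{Lu}, so $\Phi_\infty$ is a minimising tangent map. \qed

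\subsection{Proofs of Corollaries \ref{cor:spectrum} and \ref{cor:Loj}}
By Fubini's theorem a minimising tangent map on $\R^{24}$ remains one when it is regarded as a map on $\R^n$, and the energy of its link is multiplied by a factor that depends only on $n$. So $\Xi_n(N,g)$ has an accumulation point. A map into a Riemannian product is minimising if all its components are. The spectrum of $N^j$ therefore contains all sums of $j$ elements of $\Xi_n(N,g)$. By induction on $j$, its $j$-th derived set contains $j$ times that accumulation point. This proves Corollary \ref{cor:spectrum}.

Corollary \ref{cor:Loj} holds since $\om_k\to\om_\infty$ in $H^1$ and $\tau(\om_k)=0$, while $E(\om_k)\ne E(\om_\infty)$. \qed

\section{The energy of the equivariant maps}\label{sect:energy}

\subsection{An identity for the energy}
Let $(\beta,\ga)\in\mathcal A_k$. Since $g$ is comparable to the product metric, the functions $\beta'^2$, $\ga'^2$, $1-p$ and $1-b$ are integrable on $(0,\infty)$. In particular $p,b\to1$ as $s\to\infty$. We measure the failure of \eqref{eq:model} by
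$$\xi_1=\beta'-\sin\beta\cos\beta,\qquad\xi_2=\ga'-a\sin\ga\cos\ga.$$
The function $B$ from \eqref{def:BTR} satisfies $\partial_\ga B=a\sin\ga\cos\ga$ and $\partial_\beta B=10(b-b_*)\sin2\beta$. Writing $B'$ for its derivative along $(\beta,\ga)$, we hence have
\begin{align*}
\beta'^2+p(1-p)&=\xi_1^2+p',\\
\ga'^2&=\xi_2^2+2B'-20(b-b_*)\xi_1\sin2\beta-T.
\end{align*}
When we insert this into \eqref{def:Ek}, the terms containing $p'$, $20(1-\si)p$, $B'$ and $B$ combine to $(\mu(p+2\de B))'$, whose integral is $\EE_\infty$. Thus
\begin{equation}\label{eq:identity}
\begin{aligned}
\EE_k-\EE_\infty&=\int\mu\,\xi_1^2+\de\int\mu\big[\xi_2^2-20(b-b_*)\xi_1\sin2\beta+(1-\si)R\big]\\
&\quad+\de\int\si^{11}\big[k^2(1-b)-T-G\big].
\end{aligned}
\end{equation}

We first apply this to the pair $(\beta_*,\ga_*)(\cdot+\Lambda)$, which lies in $\mathcal A_k$ for $\Lambda\ge k$. The first line of the right hand side vanishes, and $T\ge0$. By \eqref{est:bstar} we have $\int\si^{11}(1-b)\le Ce^{-22\Lambda}$, while $\si^{11}G\ge ce^{-22\Lambda}$ on $[-\Lambda,0]$. Choosing $\Lambda$ to be a large multiple of $k^2$, we get
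\begin{equation}\label{est:upper}
\inf_{\mathcal A_k}\EE_k-\EE_\infty\le\de(Ck^2-c\Lambda)e^{-22\Lambda}\le-e^{-Ck^2}.
\end{equation}

For a general element of $\mathcal A_k$ we set
\begin{align*}
I_1&=\int\mu\,\xi_1^2,&I_2&=\int\mu\big(\xi_2^2+(b-b_*)^2\big),\\
I_3&=\int\si^{11}(1-b),&I_4&=\int\si^{11}(1-p)^{11}.
\end{align*}
For $\de\le\frac1{400}$ we have $20\de\abs{b-b_*}\abs{\xi_1}\le\frac12\xi_1^2+\frac\de2(b-b_*)^2$. Furthermore
$$(1-\si)R\ge(b-b_*)^2-\si\abs{b-b_*},\qquad\abs T\le441(1-b)+10\abs{b-b_*},$$
and $\abs{b-b_*}\le(1-b)+(1-p)^{11}$ by \eqref{est:bstar}. For $k\ge31$ the identity \eqref{eq:identity} therefore implies
\begin{equation}\label{est:lower}
\EE_k-\EE_\infty\ge\tfrac12\big(I_1+\de I_2+\de k^2I_3\big)-12\de I_4.
\end{equation}

\subsection{Proof of Lemma \ref{lemma:existence}}
The integrand of $\EE_k$ is the sum of $\mu(\beta'^2+\de\ga'^2)$ and a continuous potential, which is non-negative because $g$ is positive definite. The direct method hence provides a minimiser $(\beta,\ga)\in\mathcal A_k$. By \eqref{est:upper} and \eqref{est:lower} it satisfies
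\begin{equation}\label{est:I}
I_1+\de I_2+\de k^2I_3<24\de I_4.
\end{equation}
Let $s_0\in[-\infty,-k]$ be minimal so that $\beta\ge\frac\pi4$ on $(s_0,\infty)$. On this interval $q:=\cot\beta$ satisfies
\begin{equation}\label{eq:q}
1-p\le q^2\le1,\qquad\abs{q'+q}=\abs{\xi_1}/p\le2\abs{\xi_1}.
\end{equation}
Set $q_1(s)=2\int_0^se^{s'-s}\abs{\xi_1(s')}ds'$ for $s\ge0$ and $q_1=0$ otherwise. Then
$$\norm{q_1}_{L^2}^2+\norm{q_1}_{L^\infty}^2\le CI_1,$$
and $q\le e^{-s}+q_1$ on $[0,\infty)$. Hence $I_4\le C(1+I_1)$, so \eqref{est:I} gives $I_1<1$ for small $\de$.

Now let $s_1\le0$ be any real number with $s_1\ge s_0$ and $I_1\le e^{20s_1}$. Since $\mu\ge ce^{20s}$ for $s\le0$, the Cauchy--Schwarz inequality gives
$$\int_{s_1}^0e^s\abs{\xi_1}\le CI_1^{1/2}e^{-9s_1}\le Ce^{s_1}.$$
Integrating \eqref{eq:q} thus shows that
\begin{equation}\label{est:q}
q\le Ce^{s_1-s}+q_1\quad\text{on }[s_1,\infty).
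\end{equation}
As $\si^{11}\le\min(1,e^{22s})$, it follows that
\begin{equation}\label{est:I4}
I_4\le C(1+\abs{s_1})e^{22s_1}+CI_1^{11}\le C(1+\abs{s_1})e^{22s_1}.
\end{equation}
If $I_1>e^{20s_0}$, we could choose $s_1$ so that $I_1=e^{20s_1}$. Then \eqref{est:I} and \eqref{est:I4} would give $I_1\le C\de I_1$, which is false for small $\de$. So $I_1\le e^{20s_0}$. If $s_0=-\infty$, letting $s_1\to-\infty$ in \eqref{est:I4} would give $I_4=0$, contrary to \eqref{est:I}.

Thus $L:=-s_0$ is finite, $L\ge k$ and $\beta(-L)=\frac\pi4$. We may take $s_1=-L$ and conclude that
\begin{equation}\label{est:all}
I_1+I_2+k^2I_3+I_4\le CLe^{-22L}.
\end{equation}
For fixed $s_*$ the function $e^{20L}\mu$ is bounded from below on $[s_*-L,\infty)$, uniformly in $k$. Hence
$$\int_{s_*-L}^\infty\xi_1^2+\xi_2^2+(b-b_*)^2\to0\qquad\text{as }k\to\infty.$$
Gronwall's lemma now shows that $\beta(\cdot-L)\to\beta_*$ locally uniformly, and by \eqref{est:q} this convergence is uniform on $[s_*,\infty)$. On $[s_*-L,\infty)$ the function $b-b_*(p)$ tends to zero in $L^2$ and is uniformly bounded in $H^1$ on unit intervals, so it tends to zero uniformly. This proves \eqref{eq:convergence}.

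In particular $1-b\ge c$ on $[-L,1-L]$, so $I_3\ge ce^{-22L}$. Comparing this with \eqref{est:all} gives $L\ge ck^2$. Finally \eqref{est:gap} follows from \eqref{est:upper} and from $\EE_\infty-\EE_k\le12\de I_4\le CLe^{-22L}$. \qed

\subsection{Proof of Lemma \ref{lemma:profile}}
As $L-k\to\infty$, the function $\beta$ is uniformly close to $\frac\pi2$ on $[-k,\infty)$. Reflecting $\beta$ or $\ga$ at $0$ or $\frac\pi2$ does not change $\EE_k$. None of the constraints in $\mathcal A_k$ therefore restricts small variations with compact support, and $(\beta,\ga)$ is a smooth solution of
\begin{equation}\label{eq:ODE}
(\mu\beta')'=\mu K_1\sin\beta\cos\beta,\qquad(\mu\ga')'=\mu K_2\sin\ga\cos\ga,
\end{equation}
where
\begin{align*}
K_1&=1-2p+20(1-\si)+\de\big((1-\si)U_p-\si G_p\big),\\
K_2&=(1-\si)U_b-\si k^2.
\end{align*}
Neither function is constant, so by uniqueness for \eqref{eq:ODE} both take values in $(0,\frac\pi2)$. The right hand sides of \eqref{eq:ODE} are integrable near $-\infty$. Hence $\mu\beta'$ and $\mu\ga'$ have limits at $-\infty$, and these vanish because the energy is finite.

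For $s\le0$ we have $8\le K_1\le24(1-\si)$, so integrating \eqref{eq:ODE} from $-\infty$ gives
\begin{equation}\label{est:beta}
0<\beta'\le\tfrac35\qquad\text{for }s\le0.
\end{equation}
The limit of $\beta$ at $-\infty$ is $0$, since otherwise the same integration would bound $\beta'$ away from zero near $-\infty$.

By \eqref{eq:U}, \eqref{eq:convergence} and \eqref{est:beta}, we can fix $A\ge1$, depending only on $U$ and the model profiles, so that for large $k$
$$U_b\ge20\ \text{ for }s\le-A-L,\qquad U_b\le-20\ \text{ and }\ \vartheta:=\tfrac\pi2-\ga\le\tfrac12\ \text{ for }s\ge A-L.$$
For $s\le-A-L$ we then have $K_2\ge10$, as $\si k^2\le k^2e^{-2L}\to0$. Arguing as for $\beta$, we find that $\ga'>0$ there and that $\ga\to0$ at $-\infty$. On $[-A-L,A-L]$ the coefficients $K_i$ are uniformly bounded. So \eqref{eq:convergence} holds in $C^1([-A,A])$, and $\ga'>0$ on this interval as well.

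For $s\ge A-L$ the function $\kappa=\vartheta'/\vartheta$ satisfies
$$\kappa'=-K_2\frac{\sin\vartheta\cos\vartheta}\vartheta-20(1-\si)\kappa-\kappa^2.$$
Wherever $-20\le\kappa\le0$, this is at least $10(1-\si)+\si(\frac12k^2-400)\ge10$. If $\kappa\ge-20$ at some point, then $\kappa$ would therefore become positive and stay positive, which contradicts $\vartheta\to0$. Thus $\vartheta'<-20\vartheta$ on $[A-L,\infty)$. It follows that $\ga'>0$ on all of $\R$, and since $\rho=\sin\vartheta$ we obtain both parts of \eqref{est:rho}.

It also follows that $\vartheta\le Ce^{-20(s+L)}$ on $[A-L,\infty)$. As $\abs{\vartheta''}\le20\abs{\vartheta'}+Ck^2\vartheta$, interpolation on unit intervals gives $\abs{\vartheta'}\le Ck^2e^{-20(s+L)}$ there. For $s\ge-\frac23L$ we deduce from \eqref{eq:densities} that
$$r^2V_2=bU_b+(1+e^{2s})\ga'^2+k^2e^{2s}\rho^2\le-10+Ck^4e^{-40L/3},$$
which proves \eqref{est:V2}.

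We next show that $\Phi_k$ is harmonic where $z\ne0$ and $y\ne0$. The group generated by $U(11)\times U(1)$ and complex conjugation acts isometrically on the domain and on $(N,g)$, with $U(1)$ acting on $y$, $Z_0$ and $\psi_2$ with weights $1$, $1$ and $k$. The map $\Phi_k$ is equivariant. At a point $(re_1,\abs y)$ its tension field is hence tangent to the fixed point set of the stabiliser, which is the torus $\R\mathbb P^1\times S^1$ parametrised by $(\beta,\ga)$. The components of the tension field in these two directions vanish by \eqref{eq:ODE}.

The set $\{z=0\}\cup\{y=0\}$ has capacity zero and $\Phi_k$ has locally finite energy, so $\Phi_k$ is weakly harmonic on $\R^{24}$. The limits of $\beta$ and $\ga$ at $\pm\infty$ show that it is continuous away from the origin. We now use two standard facts: continuous weakly harmonic maps are smooth, and a uniformly convergent sequence of smooth harmonic maps converges smoothly on compact subsets, see \cite{GH,Jo}. The first gives the smoothness of $\Phi_k$ on $\R^{24}\setminus\{0\}$. By \eqref{eq:convergence} the second shows that $\Phi_k\to\Phi_\infty$ in $C^1$ on $S^{23}\cap\{r\ge\abs y\}$, so $r^2\abs{\na u}^2\to20$ uniformly for $s\ge0$. For $s\le0$, \eqref{eq:densities} and \eqref{est:beta} give
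$$r^2\abs{\na u}^2\le2\big(\tfrac9{25}+\tfrac14\big)+20<22.$$
This proves \eqref{est:gradu}. \qed

\section{Estimates on the quadratic forms}\label{sect:forms}

\subsection{Proof of Lemma \ref{lemma:vortex}}
In this proof all integrals and norms refer to the measure $e^{22t}dt\,d\varphi$, and $\norm\cdot$ is the $L^2$ norm. We write
$$\II(\chi)=\int\im(\bar\chi\,\partial_\varphi\chi),\qquad K=\norm{\na\chi}^2+M^2\norm{1-\abs\chi}^2.$$
Replacing $\chi$ by $\chi/\max(1,\abs\chi)$ does not increase $K$, and it changes $\II$ by at most $2\norm{1-\abs\chi}\,\norm{\na\chi}\le K/M$. We can thus assume that $\abs\chi\le1$.

Let $\Delta_*=\Delta+22\partial_t$ be the self-adjoint operator associated with our measure, and let
$$f=f_\tau=1+e^{\tau\Delta_*}(\chi-1),\qquad\tau>0.$$
This is the convolution of $\chi$ with a translated Gaussian. So $\abs f\le1$, and $f-1$ and its derivatives decay faster than exponentially in $\abs t$. The spectral theorem gives
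\begin{equation}\label{est:heat1}
\norm{\na f}^2\le K,\qquad\norm{\chi-f}^2\le\tau K,\qquad\norm{\Delta_*f}^2\le K/\tau
\end{equation}
and
\begin{equation}\label{est:heat2}
\int_0^\infty\big(\tau^{-1}\norm{\chi-f_\tau}^2+\tau\norm{\Delta_*f_\tau}^2\big)\frac{d\tau}\tau\le CK.
\end{equation}
Since $\Delta_*$ commutes with $\partial_t$ and $\partial_\varphi$, we have $\norm{\na^2f}=\norm{\Delta_*f}$. Integrating by parts in $\int\abs{\na f}^2\langle\na f,\na f\rangle$ and using $\abs f\le1$, we obtain
\begin{equation}\label{est:L4}
\norm{\na f}_{L^4}^2\le3\norm{\Delta_*f}.
\end{equation}

The one-form $\alpha=\im(\bar f\,df)$ satisfies
$$d\big((2-\abs f^2)\alpha\big)=4(1-\abs f^2)\det\na f\ dt\wedge d\varphi.$$
We multiply this by $e^{22t}$ and integrate by parts to get
$$\II(f)=-\int(1-\abs f^2)\big(\im(\bar f\,\partial_\varphi f)+\tfrac2{11}\det\na f\big).$$
Together with \eqref{est:L4} this yields
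$$\abs{\II(f)}\le C\big(M^{-1}K^{1/2}+\norm{\chi-f}\big)\big(K^{1/2}+\norm{\Delta_*f}\big).$$
On the other hand $\II(\chi)-\II(f)=\int\im\big((\bar\chi-\bar f)\,\partial_\varphi(\chi+f)\big)$, which by \eqref{est:heat1} is bounded in absolute value by $2\tau^{1/2}K$. For $M^{-2}\le\tau\le1$ we conclude that
$$\abs{\II(\chi)}\le C\big(\tau^{1/2}+M^{-1}\tau^{-1/2}\big)K+C\norm{\chi-f_\tau}\,\norm{\Delta_*f_\tau}.$$
Integrating over this range with respect to $d\tau/\tau$ and using \eqref{est:heat2}, we arrive at $2\log M\,\abs{\II(\chi)}\le CK$. \qed

\subsection{Proof of Lemma \ref{lemma:forms}}
By cutting off and mollifying, which preserves the bound $\abs{w_2}\le2$, we can approximate $w_1$ and $w_2$ in $H^1$ by elements of $C_c^\infty(\{r>0\})$. All terms in \eqref{est:Q1} and \eqref{est:Q2} converge by \eqref{est:Hardy}, so we can assume that $w_1,w_2\in C_c^\infty(\{r>0\})$.

Equation \eqref{eq:psi} for $\psi_1=\sin\ga\,\hat z$ says that $-\Delta\sin\ga=(V_1-21r^{-2})\sin\ga$. Hence
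$$Q_1(w_1)=\int b\,\abs{\na(w_1/\sin\ga)}^2-21\int r^{-2}\abs{w_1}^2.$$
As $\ga$ is increasing, we have $\partial_r(br^{20})\ge20br^{19}$. Integration by parts in $r$ then shows that \eqref{est:Hardy} remains true with the weight $b$ on both sides. This proves \eqref{est:Q1}.

We prove \eqref{est:Q2} in three steps.

\emph{Step 1: Localisation.} We choose smooth functions $\eta_1,\eta_2$ of $s$ with $\eta_1^2+\eta_2^2=1$ and $\abs{\eta_i'}\le C/L$, so that $\eta_1=1$ for $s\le-\frac23L$ and $\eta_2=1$ for $s\ge-\frac13L$. Set $w_-=\eta_1w_2$ and $w_+=\eta_2w_2$. Then
$$Q_2(w_2)=Q_2(w_-)+Q_2(w_+)-\int\big(\abs{\na\eta_1}^2+\abs{\na\eta_2}^2\big)\big(\abs{w_-}^2+\abs{w_+}^2\big).$$
Here $\abs{\na\eta_i}\le C(Lr)^{-1}$, and $Q_2(w_+)\ge100\int r^{-2}\abs{w_+}^2$ by \eqref{est:V2} and \eqref{est:Hardy}. Therefore
\begin{equation}\label{est:localise}
Q_2(w_2)\ge Q_2(w_-)+\int r^{-2}\abs{w_+}^2-\frac C{L^2}\int_{\{s\ge-2L/3\}}r^{-2}\abs{w_-}^2.
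\end{equation}

Let $\chi=1+w_-/\psi_2$. The function $\chi-1$ is smooth, has compact support in $\{r>0,\ y\ne0\}$ and vanishes for $s\ge-\frac13L$. From $\psi_2=\rho e^{ik\varphi}$ and \eqref{eq:psi} we get, after an integration by parts,
$$Q_2(w_-)=\int\rho^2\Big(\abs{\na\chi}^2+2k\abs y^{-2}\im\big((\bar\chi-1)\partial_\varphi\chi\big)\Big).$$
As $\rho$ does not depend on $\varphi$, we can replace $\bar\chi-1$ by $\bar\chi$ in this formula. We now work in the coordinates $(s,t,\varphi,\hat z)$ and with the measure
$$d\nu=\rho^2r^{-2}dx=\lambda(s)\,ds\ e^{22t}dt\,d\varphi\ d\hat z,\qquad\lambda=\rho^2e^{20s}.$$
In these coordinates $r\partial_r=\partial_s$ and $\abs y\partial_{\abs y}=\partial_t-\partial_s$. Writing $D=(\partial_t,\partial_\varphi)$ and using that $e^{2s}\le\frac12$ on the support of $\chi-1$, we have
$$r^2\abs{\na\chi}^2\ge\abs{\partial_s\chi}^2+e^{2s}\big(\abs{\partial_t\chi-\partial_s\chi}^2+\abs{\partial_\varphi\chi}^2\big)\ge\tfrac12\big(\abs{\partial_s\chi}^2+e^{2s}\abs{D\chi}^2\big).$$
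In terms of
$$\NN:=\int\big(\abs{\partial_s\chi}^2+e^{2s}\abs{D\chi}^2\big)d\nu+\int r^{-2}p^2m^2dx$$
we thus obtain
\begin{equation}\label{est:division}
Q_2(w_-)+\int r^{-2}p^2m^2\ge\tfrac12\NN+2k\int e^{2s}\im(\bar\chi\,\partial_\varphi\chi)\,d\nu.
\end{equation}

\emph{Step 2: Consequences of a bound on $\NN$.} By \eqref{est:rho}, the weight $\lambda$ is comparable to $e^{20s}$ for $s\le A-L$ and satisfies $\lambda'\le-10\lambda$ for $s\ge A-L$. Integrating by parts on each of these half-lines shows that
\begin{equation}\label{est:1d}
\int_\R\abs{f-f(A-L)}^2\lambda\,ds\le C\int_\R\abs{f'}^2\lambda\,ds
\end{equation}
for every Lipschitz function $f$ with compact support. Let $\Omega=\{-L\le s\le A-L\}$. The same properties of $\lambda$ give
$$\int_\R\lambda\,ds\le C\int_\Omega\lambda\,ds,\qquad\int_{-2L/3}^\infty\lambda\,ds\le Ce^{-3L}\int_\Omega\lambda\,ds.$$
By \eqref{est:1d} we can bound $\abs{f(A-L)}^2\int_\Omega\lambda$ by $C\int_\R\abs{f'}^2\lambda+2\int_\Omega\abs f^2\lambda$. For compactly supported Lipschitz functions $f$ of all variables we therefore get
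\begin{align}
\int\abs f^2d\nu&\le C\int\abs{\partial_sf}^2d\nu+C\int_\Omega\abs f^2d\nu,\label{est:P1}\\
\int_{\{s\ge-2L/3\}}\abs f^2d\nu&\le C\int\abs{\partial_sf}^2d\nu+Ce^{-3L}\int_\Omega\abs f^2d\nu.\label{est:P2}
\end{align}

For $s\le A-L$ we have $w_-=w_2$, and hence $m=\rho^2(\abs\chi^2-1)$. On $\Omega$ both $p$ and $\rho$ are bounded from below, so $\rho^2(1-\abs\chi)^2\le Cp^2m^2$ there. Applying \eqref{est:P1} to $1-\abs\chi$ gives
\begin{equation}\label{est:modulus}
\int(1-\abs\chi)^2d\nu\le C\NN.
\end{equation}
For $s\le-L$ the bound $\abs{w_2}\le2$ ensures that $\abs m\le4\rho\,\abs{1-\abs\chi}$, while $p\ge\frac12$ for $s\ge-L$. So \eqref{est:modulus} implies
\begin{equation}\label{est:m}
\int r^{-2}m^2\le C\NN.
\end{equation}
Next, integration by parts in $t$ gives $\int\abs{\chi-1}^2e^{22t}dt\le\int\abs{\partial_t\chi}^2e^{22t}dt$, and hence $\int_\Omega\abs{\chi-1}^2d\nu\le e^{2L}\NN$. Applying \eqref{est:P2} and \eqref{est:P1} to $\chi-1$, we find that
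\begin{equation}\label{est:wminus}
\int_{\{s\ge-2L/3\}}r^{-2}\abs{w_-}^2\le C\NN,\qquad\int r^{-2}\abs{w_-}^2\le Ce^{2L}\NN.
\end{equation}

\emph{Step 3: The cost of unwinding.} For each $\hat z$ and each $s\le-\frac13L$ we apply Lemma \ref{lemma:vortex} to $\chi(s,\cdot,\cdot,\hat z)$ with $M=e^{-s}$. We multiply the resulting estimate by $e^{2s}\lambda(s)$ and integrate over $s$ and $\hat z$. Using \eqref{est:modulus}, we get
$$\Big\vert\int e^{2s}\im(\bar\chi\,\partial_\varphi\chi)\,d\nu\Big\vert\le\frac CL\int\big(e^{2s}\abs{D\chi}^2+(1-\abs\chi)^2\big)d\nu\le\frac CL\NN.$$
Combining this with \eqref{est:localise}, \eqref{est:division} and the first part of \eqref{est:wminus} yields
$$Q_2(w_2)+\int r^{-2}p^2m^2\ge\Big(\frac12-\frac{Ck}L-\frac C{L^2}\Big)\NN+\int r^{-2}\abs{w_+}^2.$$
Since $L\ge ck^2$, the coefficient of $\NN$ is at least $\frac14$ for large $k$. The claim \eqref{est:Q2} now follows from \eqref{est:m} and the second part of \eqref{est:wminus}. \qed

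\end{document}
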